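\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{dummy}{anything}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[dummy]{Example}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\cP}{\mathcal P}
\newcommand{\VV}{\mathbf V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Smooth actions on spheres with prime power isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

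\begin{abstract}
Let $G$ be a finite group of any rank, and choose a fusion-stable unitary representation of each Sylow subgroup. Under a sharp gap hypothesis, and a condition of Milnor's type at the prime two, we realize a multiple of these representations by a smooth $G$-action on a standard sphere. In particular, every finite group acts smoothly on a sphere with isotropy of prime power order, and every group of odd order and rank $r$ does so with isotropy of rank $r-1$. The case of trivial isotropy is the existence theorem of Madsen, Thomas and Wall, which we obtain without surgery obstruction groups.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ acts on the unit sphere of each of its orthogonal representations, and a single character then governs all the Sylow subgroups. In a smooth action on a sphere, each Sylow subgroup still has the fixed point dimensions of some representation \cite{DH}. However, these representations need not extend to $G$. The subject of this paper is how freely they can be chosen.

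The free case is classical. After work of Milnor \cite{Mi} and Petrie \cite{Pe}, Madsen, Thomas and Wall \cite{MTW} proved that $G$ acts freely and smoothly on a sphere if and only if it has rank at most one and its involutions are central. Here $\rk_pG$ is the largest $r$ with $(\Z/p)^r\leq G$, and the \emph{rank} is the maximum over all $p$.

Hambleton and Yal\c c\i n proposed to construct smooth non-linear actions with prescribed isotropy for groups of higher rank. As models they built finite $G$-CW-complexes $X\simeq S^m$ out of representations of the Sylow subgroups \cite{HY1,HY2}. Reeh and Yal\c c\i n \cite{RY} determined, up to multiples, the dimension functions of such complexes on prime power subgroups. The survey \cite{HY3} describes this programme and its aim of reaching smooth actions. We start from the same data.

Let $\cP$ be the family of subgroups of prime power order, including the trivial subgroup, and let $G_p$ be a Sylow $p$-subgroup.

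\begin{Definition}
A \emph{Sylow representation} $\VV$ consists of non-zero unitary representations $V_p$ of the groups $G_p$, all of one dimension, whose characters $\chi_p$ take equal values on elements conjugate in $G$. It determines a representation $V_H$ of each $H\in\cP$, up to isomorphism. We put
\[
n(H)=\dim_\R V_H^H .
\]
A smooth action on a sphere $\Sigma$ \emph{realizes} $\VV$ if every isotropy group $G_x$ lies in $\cP$, if $T_x\Sigma\oplus\R\cong V_{G_x}$, and if $\Sigma^H\neq\emptyset$ whenever $n(H)>0$.
\end{Definition}

For such an action, the fixed set of a $p$-subgroup $H$ is a mod $p$ homology sphere of dimension $n(H)-1$. We regard $\chi_p$ as a function on all $p$-elements of $G$.

\begin{question}
Which Sylow representations have a multiple that is realized by a smooth action on a sphere?
\end{question}

Our main result places no restriction on the group or on its rank.

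\begin{thma}
Let $\VV$ be a Sylow representation of a finite group $G$ such that
\begin{enumerate}
\item[(i)] $2n(K)\leq n(H)$ whenever $H<K$ are in $\cP$;
\item[(ii)] $\chi_2(g)=0$ for every $2$-element $g$ such that some Sylow $2$-subgroup contains $g^2$ but not $g$.
\end{enumerate}
Then a multiple of $\VV$ is realized by a smooth $G$-action on a standard sphere.
\end{thma}

Condition (i) is the weak gap hypothesis. It allows fixed sets of half the dimension, and the constant $2$ cannot be lowered, even for groups of odd order (Example~\ref{ex:gap}). Condition (ii) is empty if $|G|$ is odd or $G_2$ is normal. For an involution $t$ it says that $\chi_2(t)=0$ unless $t\in O_2(G)$. Given (i), this much is necessary when the elements of odd order act freely (Proposition~\ref{prop:milnor}).

Multiples of the regular representations satisfy both conditions. So, in the range (i), Smith theory is the only constraint at odd primes.

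\begin{thmb}
Let $G$ be any finite group.
\begin{enumerate}
\item[(a)] $G$ acts smoothly on a sphere with all isotropy groups of prime power order.
\item[(b)] Let $n\geq0$ be a conjugation invariant integer function on the subgroups of odd order in $\cP$, with $n(1)>0$ and $2n(K)\leq n(H)$ for $H<K$. Some positive multiple of $n$ has the form $H\mapsto\dim\Sigma^H+1$, for a smooth $G$-action on a sphere $\Sigma$, if and only if Borel's relation
\[
n(H)-n(K)=\sum_{H<L<K}\big(n(L)-n(K)\big)
\]
holds whenever $H\lhd K$ and $K/H\cong\Z/p\times\Z/p$.
\end{enumerate}
\end{thmb}

Already the actions in (a) are far from linear. For distinct primes $p$ and $q$, the group $(\Z/pq)^2$ does not even have a homotopy representation with isotropy in $\cP$, by \cite[Lemma 6.1]{HY1}.

In any smooth action on a sphere, some isotropy group has $p$-rank at least $\rk_pG-1$. Theorem A lets us attain this bound at many primes at once. Write $\Qd(p)=(\Z/p)^2\rtimes SL_2(p)$.

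\begin{thmc}
Every finite group $G$ has a smooth action on a standard sphere, with isotropy in $\cP$, such that
\[
\rk_pG_x\leq\rk_pG-1\quad\text{for all points }x
\]
at each odd prime divisor $p$ of $|G|$ for which $\Qd(p)$ is not a subquotient of $G$, and also at $p=2$ if $G$ has a central involution. In particular, every group of odd order and rank $r\geq1$ acts smoothly on a sphere with isotropy of rank $r-1$.
\end{thmc}

For groups of rank one, Theorem C is the existence theorem of \cite{MTW}. Our proof does not use that theorem.

The usual route to smooth actions is equivariant surgery on a normal map \cite{DP}, extended to half-dimensional fixed sets by Bak and Morimoto \cite{BM}. It leaves a sequence of obstructions to be evaluated. We construct the sphere directly, as the boundary of a highly connected $G$-manifold whose intersection form is chosen in advance. Petrie's use of Brieskorn varieties \cite{Pe} is the precedent for this. The new point is that the intersection forms on all the fixed sets are determined, up to changes that can be made geometrically, by the standard form on a permutation module.

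The paper is organized as follows. In Section~\ref{sec:data} we choose a vector bundle and a unimodular lattice. In Section~\ref{sec:model} we build a finite complex with this lattice as its homology, using the finiteness obstruction in the manner of Oliver and Petrie \cite{OP}. In Section~\ref{sec:handles} we thicken it to a manifold, following Edmonds and Lee \cite{EL} but continuing to the middle dimension. Section~\ref{sec:cong} contains the main calculation, based on tom Dieck's congruences for mapping degrees. Theorem A and Corollary B are proved in Section~\ref{sec:proof}. The hypotheses are discussed in Section~\ref{sec:examples}, and Theorem C is proved in Section~\ref{sec:rank}.

\begin{Remark}
Theorem A does not answer the Question in full. We give no bound on the multiple, and we do not determine the exact condition at the prime $2$ in general. Condition (i) also excludes the dimension functions with $n(C_4)=n(C_2)>0$ that occur in \cite{HY1} for $S_5$ and $A_6$.
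\end{Remark}

\section{A vector bundle and a lattice}\label{sec:data}

We fix $\VV$ as in Theorem A. Both hypotheses are preserved under multiples, so we may assume that every non-zero $n(H)$ is at least $4$. Write $W_G(H)=N_G(H)/H$. A cell $G/H\times D^j$ has \emph{type} $H$. A \emph{$p$-equivalence} is a map inducing an isomorphism on homology with coefficients in $\Zp$.

\begin{lemma}\label{lem:smith}
Let $W$ be a finite group, let $R$ be $\Z$ or $\Zp$, and let $f$ be a map of finite-dimensional $W$-CW-complexes. Suppose that $f^Q$ is a $q$-equivalence for every prime $q$ not invertible in $R$ and every $q$-subgroup $Q\neq1$. Then the mapping cone $C_*(f;R)$ is quasi-isomorphic to a bounded complex of projective $RW$-modules, finitely generated if $H_*(f;R)$ is. If $H_*(f;R)$ is $R$-free and concentrated in one degree, then it is projective.
\end{lemma}

\begin{proof}
By Mayer--Vietoris, $f$ is a $q$-equivalence on the singular sets of a Sylow $q$-subgroup. Over that subgroup, the cone is therefore $q$-locally equivalent to a bounded free complex. Hence its Tate hypercohomology vanishes on all subgroups. The assertions follow because a cohomologically trivial $R$-free module is projective \cite[VI.8]{Br}.
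\end{proof}

\begin{proposition}\label{prop:K}
There is a finite-dimensional contractible $G$-CW-complex $B$, with isotropy in $\cP$, such that $B^H$ is simply connected and $\Zp$-acyclic for every $p$-subgroup $H$. After replacing $\VV$ by a multiple, there is a unitary $G$-vector bundle $\xi$ over $B$ with $\xi_x\cong V_{G_x}$ for all $x$.
\end{proposition}

\begin{proof}
We treat the conjugacy classes in $\cP$ by decreasing order (compare \cite[Proposition 2.2]{JMO}). Take $R=\Zp$ if $H\neq1$ is a $p$-group, and $R=\Z$ if $H=1$. For a large $j$, attach cells of type $H$ to make $B^H$ a $(j-1)$-connected complex of dimension $j$. By Lemma~\ref{lem:smith}, applied to the map to a point, $H_j(B^H;R)$ is projective over $RW_G(H)$. It becomes free after we wedge on sufficiently many orbits of $j$-spheres, by the Eilenberg swindle. Now attach $(j+1)$-cells along a basis.

The bundle exists by a theorem of L\"uck and Oliver \cite[\S2]{LO}: over a finite-dimensional $G$-CW-complex, some multiple of any compatible family of representations of the isotropy groups is the family of fibres of a $G$-vector bundle.
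\end{proof}

Put $N=8|G|$ and let $N_p$ be its $p$-part. From now on $p$ runs over the prime divisors of $N$. If $|G|$ is odd, then $G_2=1$ and $V_2$ is the trivial representation of the common dimension.

\begin{lemma}\label{lem:lattice}
There are a finite $G$-set $A=\coprod_pA_p\sqcup G\sqcup G$, where $A_p$ is a non-empty union of copies of $G/G_p$, an invariant homomorphism $w\colon\Z[A]\to\Z$, and an invariant symmetric bilinear form $\lambda^0$ on $\Z[A]$, such that:
\begin{enumerate}
\item[(a)] $w$ has a constant value $w_p\equiv1\pmod{N_p}$ on $A_p$;
\item[(b)] $\lambda^0(a,b)\equiv\delta_{ab}\pmod{N_p}$ for $a,b\in A_p$;
\item[(c)] $w(a)$ and $\lambda^0(a,ta)$ are even if $a\notin A_2$ and $t^2=1$;
\item[(d)] $w$ is onto, and $\lambda^0$ is unimodular of signature $0$ on $I=\ker w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose integers $s_p$ with $\sum s_p[G:G_p]=1$, and then integers $c_p>|s_p|$ with $c_p[G:G_p]\equiv1\pmod{N_p}$. We can take $s_p$ and $c_p$ divisible by $8$ for odd $p$. Then $s_2\equiv c_2\pmod 8$.

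For odd $p$, take an even unimodular form of rank $c_p$ and signature $s_p$. Its determinant is $1$. For $p=2$, take the diagonal form with entries $\pm1$ of rank $c_2$ and signature $s_2$. The number of entries $-1$ is divisible by $4$. In each case the form is isometric to the standard form over the $p$-adic integers, by a matrix of determinant $1$. Since $SL_{c_p}(\Z)\to SL_{c_p}(\Z/N_p)$ is onto, the form has an integral Gram matrix $E_p\equiv1\pmod{N_p}$.

Let $A_p$ consist of $c_p$ copies of $G/G_p$. On $\Z[A_p]=\Z^{c_p}\otimes\Z[G/G_p]$, let $\lambda^0$ be the tensor product of $E_p$ with the standard form. On the two remaining orbits use $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the same way. Take the orthogonal sum.

Choose $w_p\equiv1\pmod{N_p}$ with $w_p\equiv0\pmod{N/N_p}$. If $e_p$ is the sum of the entries of $E_p^{-1}$, then
\[
\sum_pw_p^2\,e_p\,[G:G_p]=1-uN
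\]
for some integer $u$. Give $w$ the values $2$ and $2u$ on the two remaining orbits. The vector $v$ defined by $\lambda^0(v,-)=w$ then has $\lambda^0(v,v)=1$. So $\Z[A]=\Z v\perp I$. Since $\Z[A]$ is unimodular of signature $1$, we obtain (d). The other statements hold by construction.
\end{proof}

Put $I_1=I$ and $\lambda^0_1=\lambda^0$. For $1\neq H\in\cP$, let $I_H$ be the kernel of the augmentation $\Z[A^H]\to\Z$, and put $\lambda_H^0(x,y)=\sum_ax(a)y(a)$. Here $x(a)$ is the coefficient of $a$ in $x$. If $H$ is a $2$-group, possibly trivial, and $t\in W_G(H)$ is an involution, define a linear form on $I_H$ by
\[
\theta^0_{H,t}(x)=-\sum_{a\in A_2^H,\ ta\neq a}x(a).
\]
For $H\neq1$ this is the sum of the coefficients at the points fixed by $t$.

\section{Construction of the finite model}\label{sec:model}

Choose a $G$-map $A\to B$ that is the same on all copies of $G/G_p$ in $A_p$. Let $\xi_a$ be the fibre over the image of $a$. By (i), $G_a$ acts effectively on the sphere $S(\xi_a)$. Since $w(a)\equiv1\pmod{|G_a|}$, there is a $G_a$-self-map $\psi_a$ of this sphere, of degree $w(a)$, that is the identity outside one free orbit of small discs. Choose these maps equivariantly, and use them as attaching maps in
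\[
Z=S(\xi)\cup\coprod_{a\in A}D(\xi_a).
\]
The bundle projection extends to a $G$-map $Z\to B$.

Let $H$ be a $p$-subgroup. If $n(H)=0$, then $Z^H=A^H$. If $n(H)>0$, then $Z^H$ is simply connected, and the inclusion of a fibre in $S(\xi)^H$ is a $p$-equivalence. In both cases the reduced $\Zp$-homology of $Z^H$ is concentrated in degree $n(H)$, where
\begin{equation}\label{eq:hom}
\widetilde H_{n(H)}(Z^H;\Zp)=I_H\otimes\Zp .
\end{equation}
For $H=1$ the same holds over $\Z$.

\begin{proposition}\label{prop:model}
After replacing $\VV$ and $\xi$ by a multiple, there is a finite $G$-CW-complex $Y$ with a $G$-map $f\colon Y\to Z$ such that:
\begin{enumerate}
\item[(a)] each cell of $Y$ has some type $H\in\cP$ and dimension at most $n(H)$;
\item[(b)] $Y^H=A^H$ if $n(H)=0$, and $Y^H$ is simply connected if $n(H)>0$;
\item[(c)] $f$ is a homotopy equivalence, and $f^H$ is a $p$-equivalence for each $p$-subgroup $H$.
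\end{enumerate}
\end{proposition}

\begin{proof}
Consider $G$-maps $f\colon Y'\to Z'$, where $Y'$ is finite, $Z'$ is finite-dimensional with finitely generated homology, and both have isotropy in $\cP$. Call $f$ \emph{admissible} if, for each $p$-subgroup $H$,
\begin{itemize}
\item $f^H$ is a bijection of finite sets when $n(H)=0$;
\item both fixed sets are simply connected when $n(H)>0$;
\item $f^H$ is a $p$-equivalence when $H\neq1$.
\end{itemize}
By Lemma~\ref{lem:smith}, the cone of an admissible map has an Euler characteristic $o(f)$ in $\widetilde K_0(\Z G)$. This group is finite \cite{Sw}.

\smallskip\noindent\emph{Step 1: a model for $S(\xi)$.}
We construct an admissible map $f_1\colon X\to S(\xi)$ in which the cells of type $H$ have dimension less than $n(H)$. Start with $\coprod_pG\times_{G_p}T_p$, where $T_p$ is the $2$-skeleton of the fibre $S(V_p)$ over the chosen point of $B^{G_p}$.

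Let $H\neq1$ be a $p$-subgroup with $d=n(H)>0$, and suppose that the larger subgroups have been treated. By (i), $\dim X^H\leq d-2$. By the $p$-local relative Hurewicz theorem, we can attach finitely many cells of type $H$ and dimension at most $d-2$, so that $X^H$ is simply connected and $H_j(f_1^H;\Zp)=0$ for $j\leq d-2$. The only remaining group is $F=H_{d-1}(f_1^H;\Zp)$. It is $\Zp$-free, hence projective over $\Zp W_G(H)$.

The character of $F$ vanishes at $p$-singular elements, by projectivity. A $p$-regular element $g\neq1$ has no fixed point in $X^H$, and acts trivially on the homology of the odd-dimensional rational homology sphere $S(\xi)^H$. Both Lefschetz numbers are zero, so the character vanishes at $g$ too. Projective $\Zp W_G(H)$-modules are determined by their characters \cite{Sw}, so $F$ is free. Attach $(d-1)$-cells along a basis. Finally, use free cells of dimension at most $2$ to make $X$ simply connected.

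\smallskip\noindent\emph{Step 2: adding a cell.}
Let $f\colon Y'\to Z'$ be admissible. Attach to $Z'$ a cell of type $H$ and dimension $j\geq3$, where $n(H)>0$. We claim that $f$ extends to an admissible map with the same obstruction, after adding at most one cell of the same type and dimension to $Y'$.

If $H=1$, leave $Y'$ unchanged. If $H\neq1$ is a $p$-group, then $u$ times the attaching class lifts to $\pi_{j-1}(Y'^H)$ for some $u$ prime to $p$. We may take $u=1+k|H|$. Attach a cell along this lift, and map it to the new cell with degree $u$. The result is admissible. The obstruction changes, up to sign, by the class induced from the $H$-module
\[
\Z/u=\Z H\Big/\Big(1+k\sum_{h\in H}h\Big),
\]
and this class is zero.

\smallskip\noindent\emph{Step 3: taking multiples.}
Write $\xi^j$ for the $j$-fold sum. The sphere bundle $S(\xi^{j+1})$ is the union of $S(\xi^j)$ and the pullback of $D(\xi^j)$ to $S(\xi)$. Let $Z_j$ be the corresponding union with the pullback of $D(\xi^j)$ to $X$. It is obtained from $S(\xi^j)$ by attaching finitely many cells. Those of type $H$ have dimension between $3$ and $(j+1)n(H)-1$.

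By the Thom isomorphism, $Z_j\to S(\xi^{j+1})$ is a $p$-equivalence on the fixed set of each $p$-subgroup $H\neq1$. Its cone is an even shift of the cone of $f_1$, in the derived category of $\Z G$. By Step 2 and induction, we obtain admissible maps $f_j\colon X_j\to S(\xi^j)$ extending $f_1$, with $o(f_j)=j\cdot o(f_1)$. Choose $m\geq1$ with $o(f_m)=0$.

\smallskip\noindent\emph{Step 4: the discs.}
Form $Z$ from $\xi^m$, with $\psi_a$ equal to the identity on the corresponding copy of $T_p$. For each $a\in A_p$, attach the cone on that copy to both $X_m$ and $S(\xi^m)$. The map remains admissible, and its cone is unchanged. As in Step 3, $S(V_p^m)$ is built from $T_p$ with cells of dimension at least $3$. So Step 2 applies to the remaining cells of $Z$.

Replace $\VV$ by $m\VV$. We now have an admissible map $f\colon Y\to Z$ with $o(f)=0$, satisfying (a) and (b). The free cells of $Y$ have dimension at most $3$.

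\smallskip\noindent\emph{Step 5: free cells.}
Put $d=n(1)$. By (i), $\dim Y<d$. Attach free cells of dimension less than $d$ to make $f$ a $(d-1)$-connected map. Then $H_*(f)$ is $\Z$-free and concentrated in degree $d$. It is therefore projective, and it is stably free because $o(f)=0$. Wedge on free orbits of $(d-1)$-spheres to make it free, and attach $d$-cells along a basis.
\end{proof}

\section{Construction of the manifold: attaching handles}\label{sec:handles}

Let $\tau$ be the pullback of $\xi\oplus\xi$ to $Y$. Order the cells of $Y$ by decreasing order of the type, taking one conjugacy class at a time, and then by increasing dimension.

A \emph{thickening} of an initial segment of $Y$ is a compact smooth $G$-manifold $M$ with one equivariant handle for each cell, a $G$-homotopy equivalence matching the cells with the cores of the handles, and a compatible isomorphism of real $G$-vector bundles $TM\cong\tau$. Then $\dim M^H=2n(H)$. We use the complex structure of $\tau$ to orient all fixed sets and their normal bundles.

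\begin{lemma}\label{lem:thicken}
Every thickening of an initial segment extends over the next cell.
\end{lemma}

\begin{proof}
Let the cell have type $H$ and dimension $j\leq d=n(H)$. If $j=0$, add $G\times_HD(V_H\oplus V_H)$.

Let $j>0$. The handles of $M^H$ have index at most $d$, so $(M^H,\partial M^H)$ is $(d-1)$-connected. Hence the attaching map can be pushed into $\partial M^H$, which has dimension $2d-1$. For $K>H$, condition (i) gives
\[
(j-1)+(2n(K)-1)<2d-1 .
\]
Also $2(j-1)<2d-1$. After a small perturbation, the sphere therefore lies among the points with isotropy exactly $H$, and embeds in the quotient of that set by $W_G(H)$. So $G/H\times S^{j-1}$ embeds in $\partial M$.

Trivialize $\tau$ over the cell as an $H$-bundle. This trivializes the normal bundle of $M^H$ along the sphere. The tangent bundle of the sphere, together with the outward normal, gives a map from $S^{j-1}$ to the Stiefel manifold of $j$-frames in $\R^{2d}$. That manifold is $(2d-j-1)$-connected, so the map is null-homotopic. A null-homotopy frames the sphere in $\partial M^H$ in such a way that $TM\cong\tau$ extends over the resulting handle.
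\end{proof}

Let $M$ be a thickening of $Y$, and put $L_H=\widetilde H_{n(H)}(Y^H)$. The map $f$ gives a homomorphism $L_H\to I_H$. By \eqref{eq:hom} it is an isomorphism at $p$ if $H$ is a $p$-group, and an isomorphism if $H=1$. We use it to regard $\lambda_H^0$ and $\theta_{H,t}^0$ as forms on $L_H$.

Let $\lambda_H$ be the intersection form of $M^H$ on $L_H$. It is symmetric, since $n(H)$ is even. If $H$ is a $2$-group, call an involution $t\in W_G(H)$ \emph{balanced} if $2n(\la H,t\ra)=n(H)$. In that case intersection with the half-dimensional submanifold $M^{\la H,t\ra}$ defines a linear form
\[
\theta_{H,t}\colon L_H\to\Z .
\]
It is invariant under the centralizer $C(t)$ of $t$ in $W_G(H)$. If $n(H)=0$, then $M^H=A^H$, so that $\lambda_H=\lambda_H^0$ and $\theta_{H,t}=\theta_{H,t}^0$.

For a finite group $\Gamma$, a \emph{$\Gamma$-norm} in a $\Gamma$-module is an element $\sum_{\gamma\in\Gamma}\gamma x$. We let $C_2=\la\sigma\ra$ act on bilinear forms by transposition.

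\begin{lemma}\label{lem:moves}
Let $d=n(H)>0$. By reattaching the $d$-handles of type $H$, and then the later handles, we can
\begin{enumerate}
\item[(a)] add any $C(t)$-norm to $\theta_{H,t}$, for a balanced involution $t$, without changing $\theta_{H,s}$ for $s$ not conjugate to $t$;
\item[(b)] add any $(W_G(H)\times C_2)$-norm to $\lambda_H$, without changing any $\theta_{H,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (i), $W_G(H)$ permutes the $d$-cells $e$ of $Y^H$ freely. The group $L_H$ is the group of $d$-cycles, so it is a direct summand of the abelian group of $d$-chains. It therefore suffices to realize the norms of $\pm e^*$ and $\pm e^*\otimes e'^*$.

Let $M_0$ be the thickening just before these handles are attached, and put $Q=\partial M_0^H$. This manifold is connected, and so is its free part, since the singular set has codimension at least $d$. When the attaching spheres are moved by homotopies in $Q$, each core is extended by the trace of its homotopy in a collar. Intersection numbers then change by those of the traces.

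(a) The fixed set $Q^t$ is non-empty and has codimension $d$. By (i), it contains a point whose isotropy in $G$ is exactly $\la H,t\ra$. Join the attaching sphere of $e$, along an arc in the free part, to a small meridian of $Q^t$ at this point, with either orientation. The new sphere is homotopic to the old one, by a homotopy that meets the singular set just once, transversely, in $Q^t$. Use it as the attaching map in Lemma~\ref{lem:thicken}. The translate of the homotopy by $g$ meets $Q^t$ exactly when $g\in C(t)$. So $\theta_{H,t}$ changes by $\pm\sum_{g\in C(t)}(ge)^*$.

(b) In the quotient of the free part of $Q$, make a finger move along an arc that lifts to an arc from the attaching sphere of $e$ to that of $e'$. This is a regular homotopy with one double point, of either sign, as in \cite[Theorem 5.8]{W}. Carry the framings and the bundle isomorphism along. Upstairs there is one free orbit of double points. Since $W_G(H)$ preserves orientations and $d$ is even, $\lambda_H$ changes by the $(W_G(H)\times C_2)$-norm of $\pm e^*\otimes e'^*$. The traces avoid the singular set.
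\end{proof}

\section{Congruences for the intersection numbers}\label{sec:cong}

Put $q_p=p^{n(1)}N_p$. For a $p$-group $\Gamma$ we use the $\Gamma$-equivariant stable homotopy category localized at $p$. There a map is invertible if it is a $p$-equivalence on all fixed sets. A self-map of a representation sphere is determined by its degrees on the fixed sets, by Segal's description of $\pi_0$ as the Burnside ring \cite[II.8]{tD}.

Let $\phi\colon S^E\to S^F$ be a map in this category, where $E$ and $F$ are complex representations. Write $d_U(\phi)\in\Zp$ for its degree on the $U$-fixed spheres. We set $d_U(\phi)=0$ if their dimensions differ. The next lemma is a form of the congruences in \cite[II.5]{tD}.

\begin{lemma}\label{lem:cong}
Suppose that $|\Gamma|$ divides $N_p$ and $\dim_{\mathbb C}E\leq n(1)$. If $q_p$ divides $d_{U'}(\phi)$ for all $U<U'\leq\Gamma$, then $|W_\Gamma(U)|$ divides $d_U(\phi)$.
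\end{lemma}

\begin{proof}
Passing to fixed points, we may assume $U=1$. In equivariant $K$-theory, $\phi$ pulls the Bott class of $F$ back to $z$ times that of $E$, with $z\in R(\Gamma)\otimes\Zp$. Restriction to the spheres fixed by $\gamma\in\Gamma$ gives
\[
z(\gamma)\,\det(1-\gamma\,|\,E/E^\gamma)=d_{\la\gamma\ra}(\phi)\,\det(1-\gamma\,|\,F/F^\gamma).
\]
The determinant on the left divides $p^{n(1)}$ in the algebraic integers. So $N_p$ divides $z(\gamma)$ for $\gamma\neq1$. Since $|\Gamma|$ divides $\sum_\gamma z(\gamma)$, it divides $z(1)=d_1(\phi)$.
\end{proof}

Call a thickening \emph{standard} at a $p$-subgroup $H\neq1$ if $\lambda_H\equiv\lambda^0_H$ modulo $q_p$ and, when $p=2$, also $\theta_{H,t}\equiv\theta^0_{H,t}$ modulo $q_2$ for all balanced $t$. This is automatic if $n(H)=0$.

\begin{proposition}\label{prop:main}
Let $H$ be a $p$-subgroup, possibly trivial, with $n(H)>0$. Let $M$ be a thickening of $Y$ that is standard at all $p$-subgroups properly containing $H$.
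\begin{enumerate}
\item[(a)] If $p=2$ and $t\in W_G(H)$ is balanced, then an odd multiple of $\theta^0_{H,t}-\theta_{H,t}$ is a $C(t)$-norm.
\item[(b)] If $p=2$, assume also that $\theta_{H,t}\equiv\theta^0_{H,t}\pmod{q_2}$ for all balanced $t$. Then $u(\lambda^0_H-\lambda_H)$ is a $(W_G(H)\times C_2)$-norm for some integer $u$ prime to $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P/H$ be a Sylow $p$-subgroup of $C(t)$ in case (a), and of $W_G(H)$ in case (b). Put $\widehat P=P\times C_2$ if $p=2$, and $\widehat P=P$ otherwise. By the transfer, it suffices to work over $\Zp$ and with these Sylow subgroups.

Choose $a_0\in A_p$ fixed by $P$. The elements
\[
x_a=a-\frac{w(a)}{w_p}\,a_0,\qquad a\in A^H\setminus\{a_0\},
\]
form a basis of $L_H\otimes\Zp$ which is permuted by $P$. An invariant linear form on a permutation module is a norm if its value on each basis element is divisible by the order of the stabilizer. Fix a pair $(a,b)$, and let $\Gamma\leq\widehat P$ be its stabilizer, where $\sigma$ interchanges the two entries. We must show that
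\begin{align}
(\theta^0_{H,t}-\theta_{H,t})(x_a)&\equiv0\pmod{|P_a/H|}&&\text{in case (a)},\label{eq:theta}\\
(\lambda^0_H-\lambda_H)(x_a,x_b)&\equiv0\pmod{|\Gamma/H|}&&\text{in case (b)}.\label{eq:lambda}
\end{align}

\smallskip\noindent\emph{Step 1: representing $x_a$ by a sphere.}
Put $V=\xi_{a_0}$. By Proposition~\ref{prop:K}, the inclusion of $S^V$ in the Thom space $\mathrm{Th}(\xi)$ is a $p$-local stable $P$-equivalence. In the cofibre sequence
\[
Z_+\longrightarrow\bigvee_{c\in A}S^{\xi_c}\longrightarrow\Sigma S(\xi)_+ ,
\]
the second map factors through $\mathrm{Th}(\xi)$. On the summand $c$, the map to $\mathrm{Th}(\xi)\simeq S^V$ has degree $w(c)$, and degree $1$ on the fixed set of each non-trivial subgroup of $P_c$.

Identify $\xi_a$ with $V$ as a complex $P_a$-representation. Let $\iota_a$ and $\iota_{a_0}$ be the inclusions of the two summands. Then $\iota_a-(w(a)/w_p)\iota_{a_0}$ maps to zero in $\mathrm{Th}(\xi)$, because all its degrees vanish. Here we use that $w(a)=w_p$ if $a\in A_p$, and that $P_a=1$ otherwise. So this map lifts to $Z_+$, and hence to $M_+$.

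Multiply the lift by a suitable integer congruent to $1$ modulo $q_p$. We obtain a pointed $P_a$-map
\[
h_a\colon S^{E}\wedge S^V\longrightarrow S^{E}\wedge M_+ ,
\]
where $E$ is a large complex representation of $P$. On the $K$-fixed sets, for $H\leq K\leq P_a$, it represents that multiple of $x_a\in L_K\otimes\Zp$. Choose these maps so that $h_{ga}=gh_ag^{-1}$ for $g\in P$.

\smallskip\noindent\emph{Step 2: the intersection map.}
Let $\eps$ be the sign character of $\widehat P$ with kernel $P$. The normal bundle of the diagonal in $M\times M$ is $\tau\otimes\eps$. After adding a collar to $M$, we have the $\widehat P$-equivariant collapse
\[
(M\times M)_+\longrightarrow\mathrm{Th}(\tau\otimes\eps)\longrightarrow\mathrm{Th}((\xi\oplus\xi)\otimes\eps)\simeq S^{V\eps\oplus V\eps},
\]
where the last equivalence is $p$-local and stable. The map $h_a\wedge h_b$ is $\Gamma$-equivariant. Composing the two and desuspending gives a stable $\Gamma$-map
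\[
\phi\colon S^{V\oplus V\eps}\longrightarrow S^{V\eps\oplus V\eps}.
\]
Let $H\leq U\leq\Gamma$ and $K=U\cap P$. Modulo $q_p$ we have
\begin{equation}\label{eq:deg}
d_U(\phi)\equiv
\begin{cases}
\lambda_K(x_a,x_b)&\text{if }U=K,\\
\theta_{K,s}(x_a)&\text{if }U=\la K,s\sigma\ra\text{ with }s\in W_G(K)\text{ balanced},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The first line is the definition of the intersection form. Suppose that $U=\la K,s\sigma\ra$ with $s\in P\setminus K$. The first projection identifies $(M\times M)^U$ with $M^K$, and the diagonal in it with $M^{\la K,s\ra}$. The two fixed spheres have dimensions $n(K)$ and $2n(K)-2n(\la K,s\ra)$. These agree exactly when $s$ is balanced, and then the degree is the stated intersection number. Finally, if $\sigma\in U$, the fixed spheres have dimensions $n(K)$ and $0$. When $n(K)=0$ the degree is a multiple of the augmentation of $x_a$, which is zero.

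\smallskip\noindent\emph{Step 3: a map for comparison.}
Suppose that $a,b\in A_p$. We define a stable $\Gamma$-map $\phi^0$ between the same spheres. Put $\Gamma_0=\Gamma\cap P$. Over $\Gamma_0$ the two spheres coincide. If $\Gamma\neq\Gamma_0$, let $T$ be the transfer to $\Gamma$ of the identity map. Then $d_U(T)=2$ for $U\leq\Gamma_0$, and $d_U(T)=0$ otherwise.
\begin{itemize}
\item If $\Gamma=\Gamma_0$, let $\phi^0$ be $1+\delta_{ab}$ times the identity.
\item If $\Gamma\neq\Gamma_0$ and $a=b$, let $\phi^0=T$.
\item Suppose that $\Gamma\neq\Gamma_0$ and $a\neq b$. If $g\sigma\in\Gamma$, then $g$ interchanges $a$ and $b$. So the Sylow $2$-subgroup $G_a$ contains $g^2$ but not $g$, and $\chi_2(g)=0$ by (ii). Hence $V\cong V\eps$ as complex $\Gamma$-representations. This gives a linear isomorphism $J$ between the two spheres, with all degrees $1$. Let $\phi^0=T-J$.
\end{itemize}
In every case $d_U(\phi^0)=1+\delta_{ab}$ for $U\leq\Gamma_0$. For the other subgroups, $d_U(\phi^0)$ is $0$ if $a=b$ and $-1$ if $a\neq b$. These are exactly the values in \eqref{eq:deg} with $\lambda_K$ and $\theta_{K,s}$ replaced by $\lambda^0_K$ and $\theta^0_{K,s}$. The one exception is $U=1$, where they agree modulo $N_p$, by Lemma~\ref{lem:lattice}(b). Our hypothesis on $M$ therefore gives
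\begin{equation}\label{eq:agree}
d_U(\phi-\phi^0)\equiv0\pmod{q_p}\qquad\text{whenever }U\cap P>H .
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
For \eqref{eq:theta} we may assume $a\in A_2$, since otherwise $P_a=1$. Take $b=ta$ and $U=\la H,t\sigma\ra$. As $t$ is central in $P/H$, the subgroup $U$ is normal in $\Gamma$, of index $|P_a/H|$. Every $U'>U$ has $U'\cap P>H$. So \eqref{eq:agree} and Lemma~\ref{lem:cong} give \eqref{eq:theta}.

For \eqref{eq:lambda}, first let $a,b\in A_p$. The extra hypothesis in (b) extends \eqref{eq:agree} to all $U>H$. So Lemma~\ref{lem:cong} applies with $U=H$.

If $a$ or $b$ lies outside $A_p$, then $H=1$ and $\Gamma\cap P=1$. There is nothing to prove unless $p=2$ and $\Gamma=\la s\sigma\ra$, with $s^2=1$ and $b=sa\notin A_2$. If $s$ is balanced, then $\theta^0_{1,s}(x_a)=0$. So in all cases $d_\Gamma(\phi)\equiv0\pmod{q_2}$, and Lemma~\ref{lem:cong} shows that $\lambda_1(x_a,x_b)$ is even. By Lemma~\ref{lem:lattice}(c), $\lambda^0(x_a,x_b)$ is even too.
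\end{proof}

\section{The proof of Theorem A}\label{sec:proof}

\begin{proof}[The proof of Theorem A]
By Lemma~\ref{lem:thicken}, $Y$ has a thickening $M$. We make it standard at the non-trivial subgroups in $\cP$, in the order used for the cells.

Let $H\neq1$ be a $p$-subgroup with $n(H)>0$, and suppose that the earlier subgroups have been treated. The multiples in Proposition~\ref{prop:main} may be taken congruent to $1$ modulo $q_p$. If $p=2$, then Proposition~\ref{prop:main}(a) and Lemma~\ref{lem:moves}(a) let us arrange that $\theta_{H,t}\equiv\theta^0_{H,t}\pmod{q_2}$. We do this for one $t$ in each conjugacy class of balanced involutions, and it then holds for all of them by equivariance. Next, for any $p$, Proposition~\ref{prop:main}(b) and Lemma~\ref{lem:moves}(b) give $\lambda_H\equiv\lambda_H^0\pmod{q_p}$. The fixed sets of the earlier subgroups are not changed.

Now take $H=1$, and adjust the forms $\theta_{1,t}$ in the same way. Proposition~\ref{prop:main}(b) then applies at every prime dividing $2|G|$. The group of invariant symmetric forms modulo norms is annihilated by $2|G|$. So $\lambda^0-\lambda_1$ is itself a norm, and one more application of Lemma~\ref{lem:moves}(b) gives $\lambda_1=\lambda^0$.

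Put $d=n(1)$. The manifold $M$ is $(d-1)$-connected of dimension $2d\geq8$, and its boundary is simply connected. It is parallelizable, since $B$ is contractible. By Lemma~\ref{lem:lattice}(d), its intersection form is unimodular of signature zero. Hence $\Sigma=\partial M$ is a homotopy sphere, and it is diffeomorphic to $S^{2d-1}$ by \cite[\S7]{KM}.

The isotropy groups lie in $\cP$, and $T_x\Sigma\oplus\R\cong V_{G_x}\oplus V_{G_x}$. If $n(H)>0$, then $M^H$ is non-empty and has no handle of top index, so $\Sigma^H\neq\emptyset$. Thus $\Sigma$ realizes $2\VV$.
\end{proof}

\begin{proof}[The proof of Corollary B]
For (a), let each $V_p$ be a multiple of the regular representation. Then $n(H)=n(1)/|H|$, and $\chi_2$ vanishes away from the identity.

In (b), Borel's relation is necessary by \cite[III.5]{tD}. If it holds, then $4n$ is a monotone Borel--Smith function on $G_p$, for each odd $p$. It is therefore the dimension function of a real representation of $G_p$ (see \cite{DH} and \cite[III.5.13]{tD}). Add up the Galois conjugates of the complexification. We get a representation $V_p$ with rational character, whose dimension function is a multiple of $n$. A rational character is determined by the fixed point dimensions of the cyclic subgroups, so $\chi_p$ respects conjugation in $G$. Let $V_2$ be regular, pass to multiples of a common dimension, and apply Theorem A.
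\end{proof}

\section{Discussion and examples}\label{sec:examples}

We first show that the constant in (i) is best possible.

\begin{example}\label{ex:gap}
Let $G=Q\times(C_7\rtimes L)$, where $Q$ and $L$ have order $3$ and $L$ acts faithfully on $C_7$. The group $G_3=Q\times L$ has three complements $L=L_0,L_1,L_2$ to $Q$, and no two of its elements are conjugate in $G$. Choose a character $\alpha_i$ with kernel $L_i$, and put
\[
V_3=6(r\alpha_0+s\alpha_1+s\alpha_2),\qquad r,s>0.
\]
Let $V_7$ be the multiple of the reduced regular representation of the same dimension. \emph{A multiple of $\VV$ is realized if and only if $r\leq2s$}, which is exactly condition (i).

Sufficiency is Theorem A. Conversely, let $\Sigma$ realize a multiple of $\VV$, with dimension function $n$, and suppose that $2n(L)>n(1)$. The group $Q$ acts freely. So $\Sigma/Q$ and $\Sigma^L/Q$ are mod $3$ cohomology lens spaces, and the fundamental class of the second is non-zero in $H_*(BQ;\mathbb F_3)$. Its Poincar\'e dual in $\Sigma/Q$ is therefore $\pm y^{(n(1)-n(L))/2}$, where $y$ generates $H^2$. The same holds for a conjugate $L'\neq L$. The product of the two duals is non-zero, so $\Sigma^L$ meets $\Sigma^{L'}$. But $\la L,L'\ra$ has order $21$, a contradiction.
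\end{example}

The next statement explains (ii) for involutions. It is a case of the extension of Milnor's theorem due to Montgomery and Yang \cite{MY}. We include a short proof, following \cite{Mi}.

\begin{proposition}\label{prop:milnor}
Let $G$ act smoothly on $\Sigma=S^m$ so that no non-trivial element of odd order has a fixed point. If $t$ is an involution with $2(\dim\Sigma^t+1)<m+1$, then $t\in O_2(G)$.
\end{proposition}

\begin{proof}
Suppose not. By the Baer--Suzuki theorem, $t$ inverts an element $g\neq1$ of odd order. Then $t'=gt$ is conjugate to $t$, and $tx\neq t'x$ for all $x$. By general position, the disjoint submanifolds $\Sigma^t$ and $\Sigma^{t'}$ lie in the interiors of disjoint discs $D$ and $D'$.

We use mod $2$ homology. The space of unordered pairs of distinct points of $\Sigma$ is the interior of a disc bundle $C$ over $\R P^m$. Its boundary is the projective bundle $\mathbb P(T\Sigma)$. The generator of $H_m(C)$ has self-intersection number $1$.

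The pairs $\{x,tx\}$ form a relative $m$-cycle in $C$, with boundary in $\mathbb P(T\Sigma|_D)\simeq\R P^{m-1}$. The homology of this subspace injects into that of $C$, so the boundary can be filled in there. The resulting cycle generates $H_m(C)$, because its preimage among ordered pairs has degree one over the first factor. The same construction with $t'$ and $D'$ gives a disjoint cycle in the same class. This is a contradiction.
\end{proof}

\begin{corollary}
Let $\VV$ satisfy \textup{(i)}. Suppose that $G_p$ acts freely on $S(V_p)$ for odd $p$, and that $\chi_2$ vanishes on elements of order at least $4$. Then a multiple of $\VV$ is realized if and only if every involution $t$ with $\chi_2(t)\neq0$ lies in $O_2(G)$.
\end{corollary}

\begin{proof}
Under (i), we have $\chi_2(t)\neq0$ exactly when $2n(\la t\ra)<n(1)$. Apply Theorem A and Proposition~\ref{prop:milnor}.
\end{proof}

\section{The proof of Theorem C}\label{sec:rank}

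Let $\mathcal T$ be a non-empty set of elements of order $p$ in $G_p$. Suppose that it contains every element of $G_p$ that is $G$-conjugate to a non-trivial power of one of its members. Define a class function by $\chi_p(1)=|G_p|\,|\mathcal T|$, by $\chi_p=-|G_p|$ on $\mathcal T$, and by $\chi_p=0$ elsewhere.

The multiplicity of an irreducible character $\rho$ in $\chi_p$ is $\sum_{g\in\mathcal T}(\rho(1)-\rho(g))$. This is a non-negative integer, so $\chi_p$ is a character. It respects conjugation in $G$. For $H\leq G_p$ we have
\[
n(H)=2\,[G_p:H]\;|\mathcal T\setminus H| .
\]
Hence (i) holds for $p$-subgroups, and $n(H)=0$ exactly when $\mathcal T\subset H$. Call $\mathcal T$ \emph{effective} if it lies in every elementary abelian subgroup of maximal rank in $G_p$. In that case $n(H)>0$ implies $\rk_pH<\rk_pG$.

\begin{proof}[The proof of Theorem C]
Let $p$ be an odd prime divisor of $|G|$ such that $\Qd(p)$ is not a subquotient of $G$. Let $J$ be the subgroup generated by the elementary abelian subgroups of maximal rank in $G_p$, and put $D=\Omega_1Z(J)$. Then $D\neq1$, and $D$ lies in each of those subgroups.

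By Glauberman's $ZJ$-theorem, in the form proved in \cite{K}, the group $N_G(D)$ controls $G$-fusion in $G_p$. So $\mathcal T=D\setminus\{1\}$ has the closure property above, and it is effective. This use of the $ZJ$-theorem is due to K\i zmaz and Yal\c c\i n \cite{KY}.

If $G$ has a central involution $z$, take $\mathcal T=\{z\}$ at the prime $2$. This set is effective, and (ii) holds because $z$ lies in every Sylow $2$-subgroup. At all remaining primes take the regular representation. Pass to multiples of a common dimension and apply Theorem A.

The last assertion follows because $\Qd(p)$ has even order.
\end{proof}

\begin{example}
Effective sets can exist when $\Qd(p)$ is a subquotient. In the symmetric group $S_m$, for odd $p\leq m$, the $p$-cycles in a Sylow $p$-subgroup generate its only elementary abelian subgroup of maximal rank. So they form an effective set. Thus $S_m$ has a smooth action on a sphere, with isotropy in $\cP$, in which the isotropy groups have $p$-rank less than $\lfloor m/p\rfloor$ for all odd primes $p\leq m$ simultaneously.
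\end{example}

\end{document}
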